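\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cD{\mathcal{D}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Cut-off approximations of elliptic equations]
{On cut-off approximations of nonconvex elliptic equations:
estimates up to the boundary and the sharp H\"older threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krylov approximated a general uniformly elliptic equation $H[v]=0$ by
the equations $\max(H[v],P[v]-K)=0$, whose solutions have locally
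bounded second derivatives. We estimate these derivatives up to the
boundary. If $H$ is $\gamma$-H\"older continuous in $x$ with
$\gamma\geq1/2$, we obtain a rate of convergence, which for $\gamma=1$
is the conjectured $1/K$. The exponent $1/2$ is sharp: for every
$\gamma<1/2$ and every dimension $d\geq300$ there is an equation whose
upper and lower approximations have different limits and whose
Dirichlet problem has a continuum of viscosity solutions.
\end{abstract}

\maketitle

\section{Introduction and main results}

Our subject is the Dirichlet problem
\begin{equation}\label{eq}
H[v](x):=H(v(x),Dv(x),D^{2}v(x),x)=0\quad\text{in }\Omega,
\qquad v=g\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\bR^{d}$ is a bounded $C^{2}$ domain and
$g\in C^{1,1}(\bar\Omega)$. Put $\rho(x)=\dist(x,\partial\Omega)$.
Let $\cS$ be the space of symmetric $d\times d$ matrices with the
operator norm. For $\delta\in(0,1]$, let $\cS_{\delta}$ consist of
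those with spectrum in $[\delta,\delta^{-1}]$. We write $H=H(u,x)$ with
$u=(u',u'')\in\bR^{d+1}\times\cS$, and always impose the following.

\begin{assumption}\label{A1}
$H$ is measurable in $x$ and Lipschitz in $u$, and
$\bar H:=\sup_{x}|H(0,x)|$ is finite. Wherever $H$ is differentiable
in $u$,
$$
H_{u''}\in\cS_{\delta},\qquad|H_{u'_{k}}|\leq\delta^{-1}\ \ (k\geq1),
\qquad-\delta^{-1}\leq H_{u'_{0}}\leq0.
$$
\end{assumption}

Krylov \cite{Kr12} constructed, from $d$ and $\delta$ alone, a convex
positively homogeneous function $P(u)=P_{0}(u'')+P_{1}(u')$. It
satisfies Assumption \ref{A1} with a smaller $\delta$, and
$P_{0}(u'')\geq\tr(au'')$ for all $a\in\cS_{\delta/4}$. His main
theorem says that for $K\geq0$ the equations
\begin{equation}\label{cut}
\max(H[v_{K}],P[v_{K}]-K)=0,\qquad
\min(H[\check v_{K}],K-P[-\check v_{K}])=0
\end{equation}
(a.e.) with boundary values $g$ are uniquely solvable in
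$C^{0,1}(\bar\Omega)\cap C^{1,1}_{loc}(\Omega)$, and that for $p>d$
\begin{equation}\label{old}
|v_{K}|+|Dv_{K}|+\rho|D^{2}v_{K}|+\|v_{K}\|_{W^{2}_{p}(\Omega)}
\leq N(\bar H+K+\|g\|_{C^{1,1}}),
\end{equation}
with $N=N(\Omega,\delta,p)$. The same holds for $\check v_{K}$.
We first improve the weight in \eqref{old}.

\begin{theorem}\label{T1}
With $N=N(\Omega,\delta)$, we have a.e.\ in $\Omega$
$$
|D^{2}v_{K}|\leq N(\bar H+K+\|g\|_{C^{1,1}})\ln(2+1/\rho).
$$
If $\partial\Omega$ and $g$ are of class $C^{2,\alpha}$,
$\alpha\in(0,1)$, then $v_{K}\in C^{1,1}(\bar\Omega)$ and
$$
|D^{2}v_{K}|\leq N(\Omega,\delta,\alpha)(\bar H+K+\|g\|_{C^{2,\alpha}}).
$$
\end{theorem}

Next we ask when $v_{K}$ and $\check v_{K}$ approximate one and the
same solution of \eqref{eq}. Consider the condition
\begin{equation}\label{hol}
|H(u,x)-H(u,y)|\leq L|x-y|^{\gamma}(1+|u|).
\end{equation}

\begin{theorem}\label{T2}
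There is $\chi=\chi(d,\delta)\in(0,1)$ such that, if \eqref{hol} holds
with $(1-\chi)/(2-\chi)<\gamma\leq1$, then \eqref{eq} has a unique
viscosity solution $w\in C(\bar\Omega)$, and for $K\geq1$
$$
\check v_{K}\leq w\leq v_{K}\leq\check v_{K}+NK^{-\beta},\qquad
\beta=\frac{\gamma(2-\chi)-(1-\chi)}{1-\chi+\gamma\chi}\geq2\gamma-1,
$$
with $N$ independent of $K$.
\end{theorem}

This covers all $\gamma\in[1/2,1]$. For $\gamma=1$ it gives
$|v_{K}-w|\leq N/K$, which is the conjecture of \cite{Kr12}. Our
principal result shows that $1/2$ cannot be replaced by any smaller
number independent of $\delta$.

\begin{theorem}\label{T3}
Let $d\geq300$ and $\gamma\in(0,1/2)$. Take any $\alpha\in(0,1/2)$ with
$\gamma<(1-\alpha)/(2-\alpha)$. There exist a ball $\Omega$, a function
$g\in C^{\infty}(\bar\Omega)$, and $H=H(u'',x)$, satisfying Assumption
\ref{A1} and \eqref{hol} with some $\delta$ and $L$, such that
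\eqref{eq} has a continuum of viscosity solutions in
$C^{1,\alpha}(\bar\Omega)$ and
$$
\inf_{K\geq0}\,(v_{K}-\check v_{K})(x)>0\quad\text{for every }x\in\Omega.
$$
\end{theorem}

\begin{remark}
We do not settle whether such examples exist for $3\leq d<300$. Nor do
we claim that the logarithm in Theorem \ref{T1}, or the rate in Theorem
\ref{T2} for $\gamma<1$, is optimal. For $\gamma=1$ see Remark
\ref{R1}.
\end{remark}

Uniqueness of viscosity solutions is due to Ishii and Lions \cite{IL}
for $\gamma>1/2$, and to Trudinger \cite{Tr} for $\gamma$ below $1/2$
by an amount depending on the ellipticity; see also
\cite[Section 5.A]{CIL} and \cite{JS}. Thus the point of Theorem
\ref{T2} is the rate. For Isaacs equations Krylov obtained the rate
$1/K$ in the Lipschitz case by probabilistic methods \cite{Kr14a}, and
a small unspecified power of $1/K$ for
$\gamma=(4-3\chi)/(8-4\chi)$ in \cite{Kr14b}. Our proof follows the
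scheme of \cite{CIL,Kr14b}, combined with a matrix inequality from
\cite{IL}. Theorem \ref{T1} is proved by viewing \eqref{cut} as an
unconstrained free boundary problem. The iteration used there is that
of Figalli and Shahgholian \cite{FS}; for boundary versions see
\cite{IM,AMP}.

Nadirashvili \cite{Na} disproved uniqueness for linear equations with
measurable coefficients. We know of no earlier example of nonuniqueness
under Assumption \ref{A1} with $H$ continuous in $x$. Ours is built on
a solution of an equation $F_{0}(D^{2}w)=0$ which is no better than
$C^{1,\alpha}$ at each point of a Cantor set of dimension close to $d$.
Producing $F_{0}$ from a function whose Hessians have uniformly
indefinite differences is the method of Nadirashvili and Vl\u adu\c t
\cite{NV}. Chu \cite{Ch} obtained large singular sets for $C^{1,1}$
solutions by placing localized profiles on a harmonic cubic. Le, Sun,
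and Tran \cite{LST} iterated localized oscillations to disprove the
$W^{1}_{1}$ estimate for linear equations.

Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S2} and
\ref{S3}. Section \ref{S4} reduces Theorem \ref{T3} to the existence of
$w$. Section \ref{S5} supplies the building block for $w$, and Section
\ref{S6} iterates it. The letters $N$ and $c$ stand for positive
constants whose values may vary, and auxiliary notation is local to the
proof in which it appears.

\section{Proof of Theorem \ref{T1}}\label{S2}

Put $p=2d$. Let $Q_{r}$ denote either the balls $B_{r}$ or the
half-balls $B_{r}\cap\{x_{d}>0\}$. In the second case all solutions and
quadratic polynomials in the next two paragraphs and in Lemma \ref{L2}
vanish on $x_{d}=0$. Write $\|f\|_{r}$ for the $L_{p}$ norm with
respect to normalized Lebesgue measure on $Q_{r}$.

Let $F:\cS\to\bR$ be convex and uniformly elliptic with $F(0)=0$. We
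use two known facts; see \cite{CC} for balls and \cite{SS,Wi} for
half-balls. First, for some $\alpha_{0}>0$, a continuous viscosity
solution of $F(D^{2}u)=0$ in $Q_{1}$ admits a quadratic polynomial $q$
with $F(D^{2}q)=0$ and
$|D^{2}q|+|x|^{-2-\alpha_{0}}|u-q|\leq N\sup|u|$. Second,
$\|D^{2}u\|_{1/2}\leq N(\sup|u|+\|F(D^{2}u)\|_{1})$ for
$u\in W^{2}_{p}(Q_{1})$.

Set $\Lambda_{0}(r)=\ln(2+1/r)$, and $\Lambda_{a}=1$ for $a>0$.

\begin{lemma}\label{L2}
Let $F$ be convex and uniformly elliptic, $|F(0)|\leq A$, $a\geq0$, and
$R\leq1$. Suppose that $u\in W^{2}_{p}(Q_{R})$ and
$$
|F(D^{2}u)|\leq A\,1_{\{|D^{2}u|\leq A\}}+e,\qquad
\|e\|_{r}\leq Ar^{a}\quad(r\leq R).
$$
Then for each $r\leq R$ there is an affine function $l$ with
$$
\sup_{Q_{r}}|u-l|\leq Nr^{2}\big(A\Lambda_{a}(r)+R^{-2}\sup|u|\big),
$$
where $N$ depends only on $d$, $a$, and the ellipticity.
\end{lemma}

\begin{proof}
Normalize $A=1$. Let $r_{j}=\theta^{j}R$ with a small $\theta$, and
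$m_{j}=\|1_{\{|D^{2}u|\leq1\}}\|_{r_{j}}$. We construct quadratic
polynomials $q_{j}$ with $F(D^{2}q_{j})=0$, starting from a multiple of
$x_{d}^{2}$, and set $\omega_{j}=r_{j}^{-2}\sup_{Q_{r_{j}}}|u-q_{j}|$.

Solve $F(D^{2}\bar u)=0$ in $Q_{r_{j}}$ with boundary values $u$. Then
$|\bar u-q_{j}|\leq r_{j}^{2}\omega_{j}$, and the Aleksandrov estimate
gives $|u-\bar u|\leq Nr_{j}^{2}(m_{j}+r_{j}^{a})$. Apply the first
fact to $\bar u-q_{j}$ and the second to $u-q_{j}$, with the operator
$F(\cdot+D^{2}q_{j})$. For a suitable $\theta$ we get $q_{j+1}$ such
that
\begin{gather*}
|D^{2}q_{j+1}-D^{2}q_{j}|\leq N\omega_{j},\qquad
\omega_{j+1}\leq\omega_{j}/4+N_{1}(m_{j}+r_{j}^{a}),\\
(|D^{2}q_{j}|-1)m_{j+1}\leq N(\omega_{j}+m_{j}+r_{j}^{a}).
\end{gather*}
Thus $y_{j}=\omega_{j}+4N_{1}m_{j}$ never exceeds $N(1+\omega_{0})$.
Moreover, $y_{j+1}\leq y_{j}/2+Nr_{j}^{a}$ whenever
$|D^{2}q_{j}|\geq N_{2}$, with $N_{2}$ large. Summing over the last run
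of such indices before $j$, we find
$|D^{2}q_{j}|\leq N(1+\omega_{0}+\sum_{i<j}r_{i}^{a})$. Take for $l$
the affine part of $q_{j}$, where $r_{j+1}<r\leq r_{j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $a=0$ for the first assertion and $a=\min(\alpha,1/2)$ for the
second. By scaling we may assume $\bar H+K+\|g\|=1$, with the relevant
norm of $g$. By \eqref{old}, $v=v_{K}$ is bounded in
$W^{2}_{p}\subset C^{1,1/2}$, so $f=K-P_{1}(v,Dv)$ is bounded in
$C^{1/2}$. We have
$$
H[v]\leq P_{0}(D^{2}v)-(3\delta/4)|D^{2}v|+N,\qquad P_{0}(D^{2}v)\leq f.
$$
Hence $|D^{2}v|\leq N$ where $H[v]=0$, and \eqref{cut} implies
\begin{equation}\label{fb}
|P_{0}(D^{2}v)-f|\leq N1_{\{|D^{2}v|\leq N\}}.
\end{equation}

Let $x_{0}\in\partial\Omega$. Take a boundary chart $\Psi$ defined on a
half-ball, with $\Psi(0)=x_{0}$, and put $u=(v-g)\circ\Psi$. Then
$(D^{2}v)\circ\Psi=J^{*}D^{2}u\,J+b$, where $J=(D\Psi)^{-1}$ is
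Lipschitz and $b$ is bounded; if $a>0$, then $b\in C^{a}$. Put
$b_{0}=b(0)$ if $a>0$, and $b_{0}=0$ otherwise. Since
$\||x|D^{2}u\|_{r}\leq Nr^{1/2}$, Lemma \ref{L2} applies with
$F(X)=P_{0}(J(0)^{*}XJ(0)+b_{0})-f(x_{0})$. The resulting $l$ has
bounded slope because $u$ is Lipschitz. As $g$ and $\Psi^{-1}$ are
$C^{1,1}$, it follows that for small $r$ the function $v$ is within
$Nr^{2}\Lambda_{a}(r)$ of an affine function on
$\Omega\cap B_{r}(x_{0})$.

Consequently, for any $x\in\Omega$ and $R=\min(\rho(x),1)$ there is an
affine $l$ with $|v-l|\leq NR^{2}\Lambda_{a}(R)$ in $B_{R}(x)$. Apply
Lemma \ref{L2} to $v-l$ in this ball, with $F=P_{0}-f(x)$ and exponent
$1/2$. It bounds the second difference quotients of $v$ at $x$ by
$N\Lambda_{a}(R)$, as required.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S3}

If $H$ is continuous, every viscosity solution $w$ of \eqref{eq}
satisfies
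\begin{equation}\label{sand}
\check v_{K}\leq w\leq v_{K}.
\end{equation}
Indeed, mollifications $v^{n}$ of $v_{K}$ satisfy
$(H[v^{n}])^{+}\to0$ in $L_{d,loc}$. The Aleksandrov estimate for
viscosity subsolutions, applied to $w-v^{n}$ in subdomains, gives
$w\leq v_{K}$. The other inequality is symmetric.

Now assume \eqref{hol}. We recall the global gradient estimate
(\cite{Sw,Wi}; see also \cite[Theorem 1.4]{SS}). Let $F(X,x)$ be
uniformly elliptic, with $F(0,x)=0$ and
$|F(X,x)-F(X,y)|\leq N|x-y|^{\gamma}|X|$. Then a function
$v\in W^{2}_{2d}(\Omega)$ equal to $g$ on $\partial\Omega$ satisfies
$$
\|v\|_{C^{1,\chi}(\bar\Omega)}\leq
N(\|F(D^{2}v,\cdot)\|_{L_{\infty}}+\|g\|_{C^{1,1}}),
$$
where $\chi$ depends only on $d$ and the ellipticity. Take for $F(X,x)$
the point nearest to $\tr X$ in an interval of large fixed length
centered at $\max(H(0,X,x),P_{0}(X)-K)$. Then $F=\tr X$ for
$|X|\leq1$, so the estimate applies, and
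$|F(D^{2}v_{K},\cdot)|\leq N(1+|v_{K}|+|Dv_{K}|)$. Also
$|v_{K}|\leq N$, because $|\max(H(0,x),-K)|\leq\bar H$. By
interpolation, $v_{K}$ is bounded in $C^{1,\chi}(\bar\Omega)$ uniformly
in $K$, and likewise $\check v_{K}$.

By Bony's maximum principle, \eqref{cut} holds in the viscosity sense.
Hence a subsequence of $v_{K}$ converges to a viscosity solution of
\eqref{eq}. In view of \eqref{sand}, it remains to prove
$v_{K}-\check v_{K}\leq NK^{-\beta}$ for large $K$.

Let $k=K/N_{2}$ and $\sigma=N_{1}k^{-\beta}\leq1$, with $N_{1},N_{2}$
to be chosen. Put $\varepsilon=k^{-(1-\gamma)/(1-\chi+\gamma\chi)}$, so
that
\begin{equation}\label{bal}
k^{1-2\gamma}\varepsilon^{2\gamma\chi}=k^{-1}\varepsilon^{2\chi-2}
=k^{-\beta}\leq1.
\end{equation}
Extend $v_{K}$ to $\bR^{d}$ and let $\varphi$ be its mollification at
scale $\varepsilon$. Then $|D(v_{K}-\varphi)|\leq N\varepsilon^{\chi}$
and $|D^{j}\varphi|\leq N\varepsilon^{1+\chi-j}$ for $j=2,3$. Fix a
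smooth $\psi\geq1$ on $\bar\Omega$ with
$\tr(aD^{2}\psi)+b\cdot D\psi\leq-1$ for all $a\in\cS_{\delta}$ and
$|b_{i}|\leq\delta^{-1}$. It suffices to show that
$$
(v_{K}-\varphi)(x)-(\check v_{K}+\sigma\psi-\varphi)(y)-k|x-y|^{2}/2\leq0
\quad\text{on }\bar\Omega\times\bar\Omega.
$$
Suppose that the left side has a positive maximum at $(x,y)$, and put
$t=|x-y|$. Comparison with $(y,y)$ gives
$t\leq N\varepsilon^{\chi}/k$. Positivity gives
$v_{K}(x)-\check v_{K}(y)\geq\sigma\psi(y)-Nt$. If $x$ or $y$ is on
$\partial\Omega$, it follows that $\sigma\leq Nt\leq Nk^{-\beta}$.

Otherwise \cite[Theorem 3.2]{CIL} provides matrices $X$ and $Y$, in the
closed second-order jets of the two functions in parentheses, such that
$$
|X|,|Y|\leq3k,\qquad X\xi\cdot\xi-Y\eta\cdot\eta\leq3k|\xi-\eta|^{2}
\quad\text{for all }\xi,\eta.
$$
The Cauchy--Schwarz inequality for this semidefinite form, in the
variables $\eta$ and $\xi-\eta$, yields $X\leq Y$ and
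$|X|^{2}\leq6k\tr(Y-X)$. The corresponding jets of $v_{K}$ and
$\check v_{K}$ have size at most $Nk$. So, for $N_{2}$ large, the
viscosity inequalities for \eqref{cut} must be realized by $H$:
\begin{gather*}
H\big(v_{K}(x),k(x-y)+D\varphi(x),X+D^{2}\varphi(x),x\big)\geq0,\\
H\big((\check v_{K}+\sigma\psi)(y),k(x-y)+D\varphi(y),
Y+D^{2}\varphi(y),y\big)\leq-\sigma.
\end{gather*}
Subtracting, and using Young's inequality and \eqref{bal}, we get
\begin{align*}
\sigma&\leq Nt^{\gamma}(|X|+\varepsilon^{\chi-1})-\delta\tr(Y-X)
+N\varepsilon^{\chi-2}t\\
&\leq N(kt^{2\gamma}+k^{-1}\varepsilon^{2\chi-2})\leq Nk^{-\beta}.
\end{align*}
In both cases $N$ is independent of $N_{1}$, so a large $N_{1}$ gives a
contradiction.\qed

\section{Reducing Theorem \ref{T3} to the construction of one function}
\label{S4}

\begin{theorem}\label{T4}
Let $d\geq300$, $\alpha\in(0,1/2)$, and $\varepsilon\in(0,1)$. There
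exist a ball $\Omega$, a compact null set $\Gamma\subset\Omega$, a
probability measure $\nu$ on $\Gamma$, and a function
$w\in C^{1,\alpha}(\bar\Omega)\cap C^{3}(\bar\Omega\setminus\Gamma)$,
smooth near $\partial\Omega$, with the following properties, where
$s=\dist(\cdot,\Gamma)$.
\begin{enumerate}
\item[(a)] $\nu(B_{r}(x))\leq Nr^{d-\varepsilon}$ for all $x$ and $r$.
\item[(b)] Off $\Gamma$ we have $s^{\alpha-1}\leq N(1+|D^{2}w|)$ and
$|D^{3}w|\leq Ns^{\alpha-2}$.
\item[(c)] For $x,x'\notin\Gamma$ the matrix $A=D^{2}w(x)-D^{2}w(x')$
satisfies $|A|\leq N\lambda_{\max}(A)$.
\item[(d)] For $x\in\Gamma$ the quotient
$|e|^{-1-\alpha}(w(x+e)+w(x-e)-2w(x))$ has a positive upper limit and a
negative lower limit as $e\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $\varepsilon\in(0,1-\alpha)$ such that
\begin{equation}\label{exp}
\gamma(2-\alpha)+\varepsilon(1-\gamma)\leq1-\alpha,
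\end{equation}
and apply Theorem \ref{T4}. Let $g$ be smooth and equal to $w$ on
$\partial\Omega$. By (c), for small $\delta_{0}$ the operator
$\mathcal P(A)=\max_{a\in\cS_{\delta_{0}}}\tr(aA)$ is nonnegative on
all differences of Hessians of $w$. Therefore
$$
F_{0}(X)=\inf_{x\notin\Gamma}\mathcal P(X-D^{2}w(x))
$$
is finite and uniformly elliptic, and $F_{0}(D^{2}w)=0$ off $\Gamma$.

Let $h$ be the Green potential of $\nu$ in $\Omega$. It is positive in
$\Omega$, zero on $\partial\Omega$, and harmonic off $\Gamma$. Summing
over dyadic annuli and using (a), we obtain
$h\in C^{1,1-\varepsilon}(\bar\Omega)$ and
$|D^{2}h|\leq Ns^{-\varepsilon}$.

Put $R=R(X)=(1+|X|)^{1/(1-\alpha)}$. By (b), there is $N_{1}$ such that
off $\Gamma$, for all small $|t|$,
\begin{equation}\label{win}
N_{1}R(D^{2}w+tD^{2}h)\,s\geq2.
\end{equation}
Define
$$
m(X,x)=c_{0}R^{\varepsilon}\min\{1,(N_{1}Rs(x)-1)^{+}\}.
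$$
Let $H(X,x)$ be the point of the interval $[F_{0}(X)-m,F_{0}(X)+m]$
nearest to $\tr X-\Delta w(x)$. Where $m=0$, in particular on $\Gamma$,
this means $H=F_{0}$.

Since $|D_{X}m|\leq Nc_{0}$, for small $c_{0}$ the operators
$F_{0}\pm m$ are uniformly elliptic, and hence so is $H$. Also
$|H-F_{0}|\leq R^{\varepsilon}$. Where $m>0$ we have
$s^{-1}\leq N_{1}R$, so that $|D_{x}m|+|D\Delta w|\leq NR^{2-\alpha}$.
By \eqref{exp},
$$
|H(X,x)-H(X,y)|\leq N\min(R^{\varepsilon},R^{2-\alpha}|x-y|)
\leq N|x-y|^{\gamma}(1+|X|).
$$
Extend $H$ to $x\in\bR^{d}$ by projection onto $\bar\Omega$. Then
Assumption \ref{A1} and \eqref{hol} hold.

We claim that $w+th$ solves \eqref{eq} for all $|t|\leq t_{0}$, if
$t_{0}>0$ is small. Off $\Gamma$, its Hessian $X$ satisfies
$\tr X-\Delta w=0$ and, by \eqref{win},
$|F_{0}(X)|\leq N|t|s^{-\varepsilon}\leq m$. Thus $H(X,x)=0$. Since
$1-\varepsilon>\alpha$, the function $w+th$ inherits (d). So no $C^{2}$
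function touches it from either side at a point of $\Gamma$, and the
claim follows. Finally, \eqref{sand} gives
$v_{K}-\check v_{K}\geq2t_{0}h$.
\end{proof}

\begin{remark}\label{R1}
By (d), $w$ is also a viscosity solution of $F_{0}(D^{2}w)=0$. By (a),
$|\{s\leq r\}|\geq cr^{\varepsilon}$ for small $r$, so (b) gives
$D^{2}w\notin L_{p}$ for $p>\varepsilon/(1-\alpha)$. Thus no exponent
$p>0$ of Hessian integrability is valid for all ellipticity constants.
Moreover, for $H=F_{0}$, (d) and $|D^{2}v_{K}|\leq NK$ imply
$\sup|v_{K}-w|\geq cK^{-(1+\alpha)/(1-\alpha)}$ along a sequence
$K\to\infty$. Hence $1/K$ is the best power rate valid for all
$\delta$.
\end{remark}

\begin{remark}
Strict monotonicity in $u'_{0}$ does not restore uniqueness. The same
proof works for $H(u'',x)-u'_{0}+w(x)$ if $h$ is the Green potential
for $1-\Delta$. In particular, the comparison principle announced in
\cite{Oh} cannot hold in the generality stated there.
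\end{remark}

\section{An auxiliary periodic function}\label{S5}

Split $\{1,\dots,d\}$ into six sets $I_{1},I_{2},J,I_{1}',I_{2}',J'$,
each with at least $\lfloor d/6\rfloor$ elements. Put
$G=I_{1}\cup I_{2}\cup J$ and $V=I_{1}'\cup I_{2}'\cup J'$. Fix two
indices in $I_{1}'$ and call them $+$ and $-$. We use the variables
$$
Y=(\xi,\ell)\in(\bR/2\pi\bZ)^{d}\times\bR^{3d+1},\qquad
z=\xi_{J},\quad y=\xi_{V},\quad q=(z,y,\ell).
$$
Distances in $\xi$ are taken on the torus, and formulas are written for
$\xi\in[-\pi,\pi)^{d}$. By $A_{I}$ we denote the principal submatrix of
$A$ with indices in $I$, and $D^{2}_{I}$ is the Hessian in $\xi_{I}$.
We often use that $|A_{I}|\leq-\tr A_{I}$ if $A\leq0$.

Let $I$ be one of the six sets and $Z$ a list of coordinates of $Y$
containing $\xi_{I}$. Consider the cubic
$$
T_{I}(Z)=\sum_{a<b<c\text{ in }I}\xi_{a}\xi_{b}\xi_{c}
+\sum_{j}Z_{j}Q_{j}(\xi_{I}),
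$$
where $Z_{j}$ runs over the other coordinates in $Z$ and the $Q_{j}$
are quadratic forms without squares. The Hessian of the first sum is an
injective linear function of $\xi_{I}$. Since $d\geq300$, we have
$\binom{|I|}{2}\geq4d+1$. So the $Q_{j}$ can be chosen to make the
linear map $Z\mapsto D^{2}_{I}T_{I}(Z)$ injective. Put
$$
S(q)=T_{J}(q),\qquad T(Y)=T_{I_{1}'}(Y)+T_{I_{2}'}(Y),\qquad
\tau=(\xi_{+}^{2}-\xi_{-}^{2})/2.
$$
The Hessians of $S$ and $T$ have zero diagonal, $D^{2}_{V}S=0$, and for
a constant $N_{0}$
\begin{equation}\label{inj}
|q|\leq N_{0}|D^{2}_{J}S(q)|,\qquad|Y|\leq N_{0}|D^{2}_{I_{i}'}T(Y)|,
\qquad|D^{2}_{V}T(Y)|\leq N_{0}|Y|.
\end{equation}

Let $n=|J|$, fix $z_{*}\in\bR^{n}$ with $|z_{*}|=1/4$, and consider the
harmonic functions
$$
h_{1}=|z-z_{*}|^{2-n}-3^{n-2},\qquad h_{2}=5^{n-2}-|z-z_{*}|^{2-n}.
$$
Let $\zeta_{i}\in C^{3}(\bR^{n})$ be the product of $(h_{i}^{+})^{4}$
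and a smooth cut-off function, supported in $\{0<|z-z_{*}|<2/3\}$ and
equal to $1$ on $U=\{1/6<|z-z_{*}|<1/2\}$. In $U$ we have
\begin{equation}\label{sub}
\Delta\zeta_{i}=12(h_{i}^{+})^{2}|Dh_{i}|^{2},\qquad
|D^{2}\zeta_{i}|\leq N\Delta\zeta_{i}.
\end{equation}

For any list $Z$ of variables put
$\vartheta(Z)=\prod_{j}\vartheta_{0}(Z_{j})$, where
$\vartheta_{0}(t)=\exp(-t^{4}/(1-t^{4}))$ for $|t|<1$ and
$\vartheta_{0}(t)=0$ otherwise. Our building block is
$W=\Phi+\eta F+\eta_{1}\Theta$, where
\begin{align*}
\Phi(q)&=B\vartheta(\ell)(\cos\xi_{-}-\cos\xi_{+})+\vartheta(q)(S+\tau),\\
F(Y)&=\vartheta((y,\ell)/r)\sum_{i=1,2}\zeta_{i}(z/r)
\sum_{a\in I_{i}}\cos\xi_{a},\\
\Theta(Y)&=\vartheta(Y/r^{2})(T+\tau).
\end{align*}
Since $|\vartheta_{0}'(t)|+|\vartheta_{0}''(t)|\leq Nt^{2}$, we have
$$
\pm D_{\pm\pm}\Phi=B\vartheta(\ell)\cos\xi_{\pm}+\vartheta(q)
+O(\xi_{\pm}^{2}),
$$
with a remainder independent of $B$. As
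$(\cos t)^{+}\leq1-t^{2}/\pi^{2}$ for $|t|\leq\pi$, we can fix $B\geq1$
such that
\begin{equation}\label{tag}
\pm D_{\pm\pm}\Phi\leq B+\vartheta(q)-\xi_{\pm}^{2},\qquad
\pm D_{\pm\pm}\Phi(0)=B+1.
\end{equation}

The numbers $r_{0},r,\eta,\eta_{1},c_{1}\in(0,1)$ will be chosen small,
\emph{in this order}. In this section $N$ is independent of all of
them, and $N_{r}$ may depend on $r$. For $\kappa\in[0,c_{1}]$ set
$$
\cD(Y)=(\partial_{i}\partial_{j}W(Y))_{i,j\leq d},\qquad
\partial_{i}=\partial/\partial\xi_{i}+\kappa\,\partial/\partial\ell_{i}.
$$
Let $O_{1}$ and $O_{2}$ be the subsets of $\{|(y,\ell)|_{\infty}<r\}$
on which $|z/r-z_{*}|<1/3$ and $1/5<|z/r-z_{*}|<2/3$, respectively.
Both contain the support of $\Theta$. Outside $O_{i}$, all second
derivatives of $W$ involving some $\xi_{a}$, $a\in I_{i}$, vanish.
Hence
\begin{equation}\label{flat}
\cD_{I_{i}}=\kappa^{2}(W_{\ell_{a}\ell_{b}})_{a,b\in I_{i}}
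\quad\text{outside }O_{i}.
\end{equation}

\begin{lemma}\label{L5}
\textup{(i)} For every $\sigma>0$,
$\sup_{|Y|\geq\sigma}\pm D_{\pm\pm}W(Y)<\pm D_{\pm\pm}W(0)$.

\textup{(ii)} The function $W$ is smooth near $0$, and
$D^{2}_{V}W-\eta_{1}D^{2}_{V}T$ has zero gradient in $Y$ at $0$.

\textup{(iii)} In $O_{1}$ we have $\pm\cD_{\pm\pm}\geq1$. Outside
$O_{1}$ we have $|\cD_{I_{1}}|\leq N_{r}\kappa^{2}$.
\end{lemma}

\begin{proof}
We have
$|D_{\pm\pm}F|+|\pm D_{\pm\pm}\Theta-\vartheta(Y/r^{2})|
\leq N_{r}\xi_{\pm}^{2}$. By \eqref{tag},
$\pm D_{\pm\pm}W\leq B+1+\eta_{1}\vartheta(Y/r^{2})$, with equality at
$0$. This gives (i). Assertion (ii) follows from
$\vartheta(Z)=1+O(|Z|^{4})$ and $D^{2}_{V}S=0$. Assertion (iii) follows
from \eqref{tag} and \eqref{flat}, since $|q|\leq Nr$ in $O_{1}$.
\end{proof}

The next lemma is the heart of the construction. Its matrix $M$ will be
the contribution of the coarser scales, which may be much smaller than
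$\cD(Y)-\cD(Y')$.

\begin{lemma}\label{key}
Let $Y=(\xi,\ell)$, $Y'=(\xi',\ell')$, $M\in\cS$, and $\mu>0$ satisfy
\begin{gather}
\kappa|\xi-\xi'|\leq|\ell-\ell'|,\qquad\kappa^{2}|Y-Y'|\leq c_{1}\mu,
\label{h1}\\
|M|\leq c_{1},\quad|M_{G}|\leq3N_{0}^{2}\mu,\quad
|M_{I_{1}}|,|M_{I_{2}}|\geq\mu,\quad|M_{aa}|\leq c_{1}\mu\ \ (a\in G).
\label{h2}
\end{gather}
Then $A=\cD(Y)-\cD(Y')+M$ has a positive eigenvalue.
\end{lemma}

\begin{proof}
Write $[f]=f(Y)-f(Y')$ and $E=[\cD]$. By \eqref{h1},
\begin{equation}\label{slow}
\kappa|[Y]|\leq2|[q]|.
\end{equation}
Suppose that $A\leq0$.

\emph{Step 1. Location of the points.}
If neither point is in $O_{i}$, then
$|E_{I_{i}}|\leq N_{r}c_{1}\mu$ by \eqref{flat} and \eqref{h1}. Then
$A_{I_{i}}$ has norm at least $\mu/2$ and trace of size at most
$N_{r}c_{1}\mu$, which is impossible. So each of $O_{1}$ and $O_{2}$
contains at least one of the points.

In particular, one of $q,q'$ has norm at most $Nr$. If the other had
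norm at least $r_{0}$, then $A_{++}$ and $A_{--}$ would have opposite
signs by \eqref{tag}. Thus $|q|,|q'|\leq r_{0}$, and
\begin{equation}\label{J}
|[D^{2}_{J}\Phi]-D^{2}_{J}S([q])|\leq Nr_{0}|[q]|.
\end{equation}
The other terms of $A_{J}$ are at most $N_{r}(\eta+\eta_{1}+c_{1})$.
Since $D^{2}_{J}S$ is traceless, $A_{J}\leq0$ and \eqref{inj} give
$|[q]|\leq N_{r}(\eta+\eta_{1}+c_{1})$. Hence $z/r$ and $z'/r$ are as
close as we like to each other, and so to the annulus
$1/5\leq|\cdot-z_{*}|\leq1/3$. The segment joining them therefore lies
in $U$.

Let $z^{i}$ be that one of $z/r$ and $z'/r$ at which $h_{i}$ is larger,
and put
$$
\varrho_{i}=h_{i}(z^{i})>0,\qquad
b_{i}=r^{-2}\Delta\zeta_{i}(z^{i})/\zeta_{i}(z^{i}).
$$
By \eqref{sub}, $1\leq b_{i}\leq N_{r}\varrho_{i}^{-2}$. Define
$$
\Sigma=-\tr A_{J}-\sum_{i}b_{i}\tr A_{I_{i}},\qquad
\Xi=\Sigma+|[q]|+(b_{1}+b_{2})\mu>0.
$$
Then $|A_{G}|\leq\Sigma$ and $b_{i}|A_{I_{i}}|\leq\Sigma$. Call a
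quantity \emph{negligible} if its ratio to $\Xi$ can be made
arbitrarily small, uniformly in $Y,Y',M,\mu,\kappa$, by the ordered
choice of the parameters. We shall show that $\Xi$ is negligible, which
is absurd.

\emph{Step 2. The contribution of $\eta_{1}\Theta$ to $E$ is negligible,
even after multiplication by $b_{1}+b_{2}$.}
This contribution is zero unless one of the points is in the support of
$\Theta$. In that case $b_{i}\leq N_{r}$, and at that point
$\vartheta((y,\ell)/r)$, $\zeta_{i}(z/r)$, and $|D\zeta_{i}(z/r)|$ are
bounded below. So, for $a\in I_{1}\cup I_{2}$, the entry $E_{aa}$
controls $\eta[\cos\xi_{a}]$, and the entries $E_{aj}$, $j\in J$,
control $\eta[\sin\xi_{a}]$. By \eqref{slow}, the errors are at most
$N_{r}(|[q]|+\eta_{1}|[Y]|)$. As $|E_{G}|\leq N\Xi$, we obtain
$$
\eta|[Y]|\leq N_{r}(\Xi+\eta_{1}|[Y]|).
$$
Thus $|[Y]|\leq N_{r}\Xi/\eta$, and the quantity in question is at most
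$N_{r}\eta_{1}\Xi/\eta$.

\emph{Step 3. The diagonal blocks.}
Put $f_{a}=\eta\vartheta((y,\ell)/r)\cos\xi_{a}$ and
$\Lambda_{i}=\sum_{a\in I_{i}}[f_{a}]$. Define $R_{0},R_{1},R_{2}$ by
\begin{align}
A_{I_{i}}&=-\zeta_{i}(z^{i})\operatorname{diag}([f_{a}])_{a\in I_{i}}
+M_{I_{i}}+R_{i},\label{bI}\\
A_{J}&=D^{2}_{J}S([q])+r^{-2}\sum_{i}\Lambda_{i}D^{2}\zeta_{i}(z^{i})
+M_{J}+R_{0}.\label{bJ}
\end{align}
We claim that $R_{0}$ and $b_{i}R_{i}$ are negligible. By Step 2 we may
disregard $\Theta$.

At both points $\zeta_{i}\leq\varrho_{i}^{4}\leq N\varrho_{i}^{3}$, and
$|[\zeta_{i}(z/r)]|\leq N_{r}\varrho_{i}^{3}|[q]|$. The terms of
$\cD_{I_{i}}$ that are linear in $\kappa$ are products of
$\kappa\eta\zeta_{i}(z/r)$ and smooth functions. Hence \eqref{slow} and
\eqref{h1} give
$$
b_{i}|R_{i}|\leq N_{r}b_{i}(\eta\varrho_{i}^{3}|[q]|+\kappa^{2}|[Y]|)
\leq N_{r}(\eta+c_{1})\Xi.
$$
Since $\Phi$ depends only on $q$, \eqref{J} and \eqref{slow} give
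$|R_{0}|\leq(Nr_{0}+N\kappa+N_{r}\eta)|[q]|$. The claim follows.

\emph{Step 4. Conclusion.}
Substitute \eqref{bI} and \eqref{bJ} into the definition of $\Sigma$.
The terms with $\Lambda_{i}$ cancel by the choice of $b_{i}$, the
matrix $D^{2}_{J}S$ is traceless, and $|M_{aa}|\leq c_{1}\mu$. So
$\Sigma$ is negligible.

The off-diagonal part of $M_{I_{i}}$ has norm at least $\mu/2$. The
off-diagonal part of \eqref{bI} therefore shows that $b_{i}\mu$ is
negligible. The trace of \eqref{bI} shows that
$b_{i}\zeta_{i}(z^{i})\Lambda_{i}$ is negligible. By \eqref{sub}, so is
$r^{-2}\Lambda_{i}D^{2}\zeta_{i}(z^{i})$. Now \eqref{bJ} and
\eqref{inj} show that $|[q]|$ is negligible. Hence $\Xi$ is negligible,
and the lemma is proved.
\end{proof}

\section{Proof of Theorem \ref{T4}}\label{S6}

Let $W_{k}=W$ for even $k$. For odd $k$, let $W_{k}$ be the function
obtained by interchanging the primed and unprimed sets of indices. We
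use the same constants for both and denote the associated matrices by
$\cD^{k}$. Thus the sets $V,I_{1}',I_{2}'$ of $W_{k-1}$ are the sets
$G,I_{1},I_{2}$ of $W_{k}$.

We choose small numbers $\sigma,\sigma_{1},\lambda$, in this order, and
put $\kappa=\lambda/\sigma_{1}$; in $\cD^{0}$ only, we take $\kappa=0$.
In Steps 1--3 the constants $N$ and $c$ do not depend on $\lambda$.

\emph{Step 1. Construction.}
Let $\cN=\{n\in\bZ^{d}:2\pi\kappa|n|_{\infty}\leq\sigma_{1}\}$. The
number of its elements is of order $\lambda^{-d}$. So for small
$\lambda$ there is an injective map
$$
\iota:\cN\to\lambda^{1/2}\bZ^{2d+1}\cap B_{\sigma_{1}/2}.
$$
A \emph{cell} $Q$ of generation $k$ has a center $x_{Q}$ and a label
$L_{Q}\in\bR^{2d+1}$, and is the cube
$$
Q=\{x:|\xi_{Q}(x)|_{\infty}\leq\sigma_{1}\},\qquad
\xi_{Q}(x)=\lambda^{-k}(x-x_{Q}).
$$
Generation $0$ consists of one cell, with center and label $0$. A cell
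$\hat Q$ of generation $k-1$ has one child $Q$ for each \emph{digit}
$n\in\cN$, given by
$$
x_{Q}=x_{\hat Q}+2\pi\lambda^{k}n,\qquad
L_{Q}=\iota(n)+\lambda^{1/2}L_{\hat Q}.
$$
The children are disjoint and lie in the concentric half of $\hat Q$,
and always $|L_{Q}|\leq\sigma_{1}$. Let $\Gamma_{k}$ be the union of
the cells of generation $k$. Put $\Gamma=\bigcap_{k}\Gamma_{k}$,
$\Omega=B_{\sigma}$, and $\Gamma_{-1}=\bar\Omega$.

For any cell $Q$ and $x\in\bR^{d}$ let
$$
Y^{Q}(x)=\big(\xi_{Q}(x)/\lambda\bmod2\pi,\ \xi_{Q}(x)/\sigma_{1},\
L_{Q}\big),
$$
the last two components forming $\ell$. Set $Y_{0}(x)=(x,0,0)$. For
$k\geq1$, set $Y_{k}=Y^{Q}$ on each cell $Q$ of generation $k-1$.
Define
$$
w=\sum_{k\geq0}\phi_{k},\qquad
\phi_{k}=\lambda^{k(1+\alpha)}W_{k}(Y_{k})\ \text{ on }\Gamma_{k-1},
\qquad\phi_{k}=0\ \text{ elsewhere}.
$$
Since $W_{k}$ vanishes for $|\ell|_{\infty}\geq1$, we have
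$\phi_{k}\in C^{3}(\bar\Omega)$ and
\begin{equation}\label{size}
|D^{j}\phi_{k}|\leq N\lambda^{k(1+\alpha-j)}\ \ (j\leq3),\qquad
D^{2}\phi_{k}=\lambda^{k(\alpha-1)}\cD^{k}(Y_{k})\ \text{ on }\Gamma_{k-1}.
\end{equation}
In particular, $w\in C^{1,\alpha}(\bar\Omega)$, and $w=\phi_{0}$ is
smooth near $\partial\Omega$. On a cell $Q$ of generation $k\geq1$ with
digit $n$ and parent $\hat Q$,
\begin{equation}\label{loc}
Y_{k}=\big(\xi_{Q},\ \kappa(\xi_{Q}+2\pi n),\ L_{\hat Q}\big).
\end{equation}
Hence $|Y_{k}|_{\infty}\leq2\sigma_{1}$ on $\Gamma_{k}$ for all
$k\geq0$.

\emph{Step 2. The labels control the earlier generations.}
For $x,x'\in\Gamma_{j-1}$ put $t_{j}=|Y_{j}(x)-Y_{j}(x')|$. We claim
that, for $j\geq1$,
\begin{equation}\label{mem}
t_{j-1}\leq N\lambda^{-1/2}t_{j}.
\end{equation}
Let $Q\ni x$ and $Q'\ni x'$ be the cells of generation $j-1$. Then
$t_{j}$ dominates both $|\xi_{Q}(x)-\xi_{Q'}(x')|$ and
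$|L_{Q}-L_{Q'}|$. This settles the case $j=1$. If $j\geq2$ and the
digits of $Q$ and $Q'$ differ, then $t_{j}\geq\lambda^{1/2}/2$ and
$t_{j-1}\leq N$. If the digits agree, then
$L_{Q}-L_{Q'}=\lambda^{1/2}(L_{\hat Q}-L_{\hat Q'})$, and \eqref{mem}
follows from \eqref{loc}.

\emph{Step 3. Proof of \textup{(c)}.}
Let $x,x'\notin\Gamma$, and let $k$ be the least index with
$x,x'\notin\Gamma_{k}$. Put
$$
A=\lambda^{k(1-\alpha)}(D^{2}w(x)-D^{2}w(x'))=E+M,
$$
where $E$ comes from $\phi_{k}$ and $M$ from
$\phi_{0},\dots,\phi_{k-1}$. We show that $A$ has eigenvalues of both
signs comparable to $|A|$. If $k=0$, this follows by looking at
$A_{V}$, from Lemma \ref{L5}(ii) and \eqref{inj}. Let $k\geq1$. By
symmetry we may assume that $x$ lies in a cell $Q$ of generation $k-1$.
By \eqref{size}, $|A|\leq N$ and $|M|\leq N\lambda^{1-\alpha}$.

\emph{Case 1: $x'\notin\Gamma_{k-2}$ or $|Y_{k-1}(x')|>\sigma$.}
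Then $x'\notin\Gamma_{k-1}$, so $E=\cD^{k}(Y_{k}(x))$. Apply Lemma
\ref{L5}(i) to $W_{k-1}$ and recall that
$|Y_{k-1}(x)|_{\infty}\leq2\sigma_{1}$. The generations before $k-1$
contribute $O(\lambda^{2-2\alpha})$ to $M$. Hence
$\pm M_{\pm\pm}\geq c\lambda^{1-\alpha}$, where $\pm$ are the
distinguished indices of $W_{k-1}$. These belong to the set $I_{1}$ of
$W_{k}$. By Lemma \ref{L5}(iii) for $W_{k}$, either
$|E_{I_{1}}|\leq N\lambda^{2}$, or $E$ has a diagonal entry $\geq1$ and
another one $\leq-1$. In both situations
\begin{equation}\label{far}
\lambda_{\max}(A),\ \lambda_{\max}(-A)\geq c\lambda^{1-\alpha}.
\end{equation}

\emph{Case 2: $x'\in\Gamma_{k-2}$ and $|Y_{k-1}(x')|\leq\sigma$.}
Put $e=Y_{k-1}(x)-Y_{k-1}(x')$, $t=|e|$, and $Y=Y^{Q}(x)$. We first
find $Y'=(\xi',\ell')$ such that
\begin{equation}\label{Y}
E=\cD^{k}(Y)-\cD^{k}(Y'),\qquad\kappa|\xi-\xi'|\leq|\ell-\ell'|,\qquad
|Y-Y'|\leq Nt/\lambda.
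\end{equation}
If $k=1$, take $Y'=Y^{Q}(x')$. If $k\geq2$, let $n$ be the digit of
$Q$, and write
$$
Y_{k-1}(x')=(\omega,\kappa(\omega+2\pi n'),L_{\hat Q'}),\qquad
|\omega|\leq\sigma,\quad n'\in\bZ^{d},
$$
where $\hat Q'$ is the cell of generation $k-2$ containing $x'$. If
$n'\in\cN$, let $Q'$ be the child of $\hat Q'$ with digit $n'$ and take
$Y'=Y^{Q'}(x')$. If $n'\notin\cN$, then $x'\notin\Gamma_{k-1}$, and we
take $\xi'=\xi$ and any $\ell'$ with $|\ell'|_{\infty}=2$. The first
two relations in \eqref{Y} hold by construction. The third follows from
\eqref{loc} if $n=n'$. If $n\neq n'$, it holds because $t\geq\kappa$
and $|Y-Y'|\leq N$.

Since $\alpha<1/2$, \eqref{size} and \eqref{mem} show that the
generations before $k-1$ contribute to $M$ at most
$$
N\lambda^{1-\alpha}t\sum_{m\geq1}(N\lambda^{1/2-\alpha})^{m}
\leq N\lambda^{1-\alpha}\lambda^{1/2-\alpha}t.
$$
In particular $|A|\leq Nt/\lambda$, and we may assume $t>0$. Let $G$
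refer to $W_{k}$ and $T$ to $W_{k-1}$. Lemma \ref{L5}(ii) gives
$$
|\lambda^{\alpha-1}M_{G}-\eta_{1}D^{2}_{G}T(e)|
\leq(N'\sigma+N\lambda^{1/2-\alpha})t,
$$
where $N'$ depends only on $W_{0}$ and $W_{1}$. Put
$\mu=\eta_{1}\lambda^{1-\alpha}t/(2N_{0})$. By \eqref{inj}, for small
$\sigma$ and $\lambda$ both matrices
$\pm M-(c_{1}\mu/2)\mathrm{Id}$ satisfy \eqref{h2}. By \eqref{Y},
$$
\kappa^{2}|Y-Y'|\leq N\lambda t\leq N\lambda^{\alpha}\mu,
$$
so \eqref{h1} holds as well. Lemma \ref{key}, applied to $(Y,Y')$ and
to $(Y',Y)$, yields
$$
\lambda_{\max}(\pm A)\geq c_{1}\mu/2\geq c\lambda^{2-\alpha}|A|.
$$
This proves (c), with a constant depending on $\lambda$ but not on $k$.

\emph{Step 4. The remaining assertions.}
Let $x\in\Gamma$, and let $e$ be $\sigma_{1}\lambda^{k}$ times the
coordinate vector with the index $\pm$ of $W_{k}$. On the segment from
$x-e$ to $x+e$ we have $Y_{k}\in O_{1}$. By Lemma \ref{L5}(iii), the
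corresponding second difference of $\pm\phi_{k}$ is at least
$\sigma_{1}^{2}\lambda^{k(1+\alpha)}$. By \eqref{size}, those of all
other $\phi_{j}$ total at most
$N\lambda^{1-\alpha}\lambda^{k(1+\alpha)}$ in absolute value. For small
$\lambda$ this proves (d).

Now fix $\lambda$ so small that also
$\lambda^{\varepsilon-d}\leq|\cN|<\lambda^{-d}$, and allow the
constants to depend on it. Then $|\Gamma|=0$. Let $\nu$ give mass
$|\cN|^{-k}$ to each cell of generation $k$. A ball of radius
$\lambda^{k}$ meets at most $N$ such cells, which gives (a).

On $\Gamma_{k-1}\setminus\Gamma_{k}$ we have
$c\lambda^{k}\leq s\leq N\lambda^{k}$. So the bound for $D^{3}w$ in (b)
follows from \eqref{size}. The lower bound for $1+|D^{2}w|$ is trivial
for $k\leq1$. For $k\geq2$ it follows from \eqref{far} with a fixed
$x'\notin\Gamma_{0}$. Theorem \ref{T4} is proved, and with it Theorem
\ref{T3}.\qed

\end{document}
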